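# Maass cusp forms on noncongruence subgroups of fixed level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a compact interval $I\subset(\frac14,\infty)$ and a large level $N$. We prove that almost every subgroup of $\Gamma(N)$ of level $N$ and large index has no new Maass cusp form with eigenvalue in $I$. For an explicit family of normal subgroups of the modular group, the number of cusp forms with eigenvalue in $I$ is smaller than the index by a power. The proof uses no deformation theory, and rests on a resolvent estimate for one infinite cover.

## 1. Introduction

### 1.1. Cusp forms on subgroups of the modular group

Let $I\subset(\frac14,\infty)$ be a compact interval. For a non-uniform lattice $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$, let $\mathcal N(\Gamma,I)$ be the dimension of the span of the Maass cusp forms with Laplace eigenvalue in $I$. For congruence subgroups of $\mathrm{PSL}_2(\mathbb Z)$, this number is asymptotic to a positive multiple of the index. This is due to Sarnak for principal congruence subgroups and to Finis and Lapid in general; see [FLM, FL].

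Phillips and Sarnak [PS1] predicted that such an abundance of cusp forms is exceptional. The evidence comes from deforming the surface or a character [PS1, PS2, Wo, Lu, HJ]. It therefore concerns a generic member of a continuous family, and says nothing about a given subgroup of the modular group. Noncongruence subgroups can have cusp forms for reasons of symmetry [Ve, St]. In the opposite direction, we know of no unconditional bound in the literature that improves on the general estimate $O(\text{index})$.

We prove the prediction for noncongruence subgroups in the aspect where the eigenvalue stays in $I$ and the index grows. Recall that the *level* of a finite index subgroup of $\mathrm{PSL}_2(\mathbb Z)$ is the least common multiple of its cusp widths. A subgroup of level $N$ is a congruence subgroup only if it contains $\Gamma(N)$ [Wh].

**1.1.1. Theorem.** *There is $N_0=N_0(I)$ with the following property. Fix $N\ge N_0$, and choose uniformly at random a subgroup of $\Gamma(N)$ of index $n$ and level $N$. With probability tending to $1$ as $n\to\infty$, every Maass cusp form for this subgroup with eigenvalue in $I$ is invariant under $\Gamma(N)$.*

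There is also a statement about explicit groups. Let $\zeta=e^{2\pi i/N}$. The projective Burau representation (cf. [FK])
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\mapsto\begin{pmatrix}\zeta&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&-1\\1&0\end{pmatrix}\mapsto\begin{pmatrix}0&-1\\\zeta&0\end{pmatrix}\tag{1.1}$$
maps $\mathrm{PSL}_2(\mathbb Z)$ to $\mathrm{PGL}_2(\mathbb Z[\zeta])$. For a non-zero ideal $\mathfrak m\subset\mathbb Z[\zeta]$, let $\Gamma(N;\mathfrak m)$ be the kernel of its reduction modulo $\mathfrak m$.

**1.1.2. Theorem.** *For each $N\ge N_0(I)$ there is $\delta>0$ such that, for all $\mathfrak m$,*
$$\mathcal N(\Gamma(N;\mathfrak m),I)\ll_{N,I}[\mathrm{PSL}_2(\mathbb Z):\Gamma(N;\mathfrak m)]^{1-\delta}.$$

This follows from a result for an arbitrary non-uniform lattice $\Gamma$. Let $Q_N$ be the quotient of $\Gamma$ by the normal closure of the $N$-th powers of its primitive parabolic elements. For large $N$ it is a cocompact Fuchsian group (§2.1). For the modular group it is the triangle group $(2,3,N)$.

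**1.1.3. Theorem.** *There are $N_0,c,C>0$, depending only on $\Gamma$ and $I$, with the following property. Let $N\ge N_0$ and $R\ge10$. Let $H\subset Q_N$ be a subgroup of finite index whose non-trivial elements move every point of the hyperbolic plane by at least $2R$. Then its preimage $\Gamma_H\subset\Gamma$ satisfies*
$$\mathcal N(\Gamma_H,I)\le CNe^{-cR/N}\,[\Gamma:\Gamma_H].$$

We do not compute $N_0$. The method says nothing about eigenvalues near $\frac14$, or about large eigenvalues for one fixed group. In particular, it does not decide whether Weyl's law fails for a given noncongruence subgroup.

### 1.2. Overview of the method

All the surfaces above are quotients of a single infinite surface $Y$, with deck group $Q_N$. Conformally, $Y$ is the hyperbolic plane minus a sparse periodic set of points. Away from these points the two metrics are close, as in Brooks's work on Platonic surfaces [Br].

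A wave on $Y$ that meets a puncture loses its constant term, which escapes up the cusp. A cusp form is a wave that never loses anything. Theorem 4.1.1 says that every wave with energy in $I$ is lost within a distance $O(N)$: outside the cusps, the resolvent kernel decays exponentially in $L^2$, uniformly up to the real axis.

The punctures scatter waves at the same rate at which they absorb them, so scattering cannot be treated as a small error. We use instead a continuity argument in the imaginary part of the spectral parameter. Suppose that the estimate holds with some large constant, and let $N\to\infty$.

1. A Morawetz-type inequality [Mw] produces a limit of the resolvents on the hyperbolic plane.
2. The limit has a reflection coefficient at almost every boundary point. Ergodicity of the horocycle flow forces it to vanish. This is close in spirit to the stability argument of [ASW] for random operators on trees.
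3. The Eisenstein series of $Y$ therefore converge to $y^s$. Their norms are controlled by conservation of flux. Using them as test functions, we recover the estimate with a better constant.

The passage to random covers uses strong convergence, following Hide and Magee [HM].

### 1.3. Notational conventions

The upper half plane is $\mathbb H$, with distance $d$, balls $B(o,R)$, area $dA_0$, gradient $\nabla$ and Laplacian $\Delta_0\ge0$. The lattice $\Gamma$ and the interval $I$ are fixed, and $N$ is always large. Implied constants depend only on $\Gamma$, $I$ and fixed test functions, unless indicated.

The spectral parameter is
$$z=\lambda+i\varepsilon=s(1-s),\qquad s=\sigma-it,\qquad\lambda\in I,\quad0\le\varepsilon\le\varepsilon_1,$$
with $\sigma\ge\frac12$ and $t>0$. Thus $\varepsilon=t(2\sigma-1)$ and $t\asymp1$. We choose $\varepsilon_1>0$ so that $\sigma\le\frac34$. We fix $a\ge4$ with $(a-2)^2\ge|z|$ for all such $z$. We also fix a smooth cutoff $\vartheta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

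By the *interior estimate* we mean the following standard fact. If $\Delta_0u=Vu+f$ on $B=B(w,\frac14)$ with $V$ bounded, then
$$|u(w)|^2+|\nabla u(w)|^2\ll\int_B|u|^2dA_0+\sup_B|f|^2.$$

## 2. Cusps and cone points

### 2.1. The infinite cover

Let $X=\Gamma\backslash\mathbb H$. Each cusp has a standard coordinate $x+iy$ with $x\in\mathbb R/\mathbb Z$. By Shimizu's lemma the regions $y>1$ are embedded and disjoint.

Fill every cusp with a cone point of order $N$. The resulting compact complex orbifold is hyperbolic, and we write it as $Q\backslash\mathbb H$, with $Q=Q_N$. Let $P\subset\mathbb H$ be the preimage of the new points, and put
$$Y=\mathbb H\smallsetminus P.$$
Then $Y\to X$ is a Galois covering of orbifolds with group $Q$. The metric of $X$ lifts to the complete hyperbolic metric of $Y$, with area $dA=\rho\,dA_0$ and Laplacian $\Delta=\rho^{-1}\Delta_0$. The symbols $d$, $B$ and $\nabla$ will still refer to $\mathbb H$. Norms on $Y$ are taken with respect to $dA$.

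For $p\in P$ and $b\ge1$, let $U_p(b)$ be the component around $p$ of the preimage of $\{y>b\}$. It is the cusp $\{x\in\mathbb R/N\mathbb Z,\ y>b\}$. Put
$$Y'=Y\smallsetminus\bigcup_{p\in P}U_p(aN).$$

**2.1.1. Lemma.**

1. *We have $\rho\ge1$ and $\int_{Q\backslash\mathbb H}(\rho-1)\,dA_0\ll1/N$.*
2. *The set $\{d(\cdot,P)\ge\frac12\}$ lies in $Y'$, and $\rho\ll1$ on it.*
3. *The injectivity radius of $Y$ is $\gg1$ on $Y'$.*

*Proof.* The first claim follows from the Schwarz–Pick lemma and Gauss–Bonnet.

For the second, $U_p(N)\cup\{p\}$ is a holomorphic disc with coordinate $e^{2\pi i(x+iy)/N}$. Schwarz–Pick gives $U_p(aN)\subset B(p,\frac12)$. Applied to a disc $B(w,\frac12)\subset Y$, it also bounds $\rho(w)$.

For the third, the hyperbolic elements of $\pi_1(Y)\subset\Gamma$ have translation length $\gg1$. Its parabolic elements translate by multiples of $N$ in the standard coordinates. ∎

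To let $N$ vary, we choose a cusp of $X$ and conjugate $\Gamma$ so that this cusp is $\infty$, with stabilizer generated by $T:w\mapsto w+1$. Let $\pi_N:\mathbb H\to Y$ be the universal covering, and let $\gamma_N\in Q$ be the image of $\gamma\in\Gamma$, so that $\pi_N\gamma=\gamma_N\pi_N$. Conjugating $Q$, we arrange that $\pi_N(i)=i$ and $\pi_N'(i)>0$.

Let $p\in P$ correspond to $\infty$, and put $d_N=d(p,i)$. Let $(r,\theta)$ be polar coordinates at $p$ with $\theta(i)=0$, and put $\xi=N\theta/2\pi\in\mathbb R/N\mathbb Z$.

**2.1.2. Lemma.** *As $N\to\infty$, the following hold.*

1. *We have $\pi_N\to\mathrm{id}$ and $\gamma_N\to\gamma$. For compact $B\subset\mathbb H$ we have $d(B,P)\to\infty$ and $\rho\to1$ on $B$, and the $Q$-translates of $B$ have overlap $O_B(1)$.*
2. *We have $e^{d_N}\asymp N$. For the right orientation of $\theta$, we have $r-d_N\to-\log y$ and $\xi\to x$, smoothly on compact subsets of $\mathbb H$.*
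3. *We have $B(p,d_N-1)\subset U_p(1)\cup\{p\}\subset B(p,d_N+1)$.*

*Proof.* (1) The squared hyperbolic derivative of $\pi_N:\mathbb H\to\mathbb H$ is $1/\rho\circ\pi_N$. By Lemma 2.1.1 it tends to $1$ in $L^1(X)$. Every limit of $\pi_N$ is therefore an automorphism, and the normalization makes it the identity. This gives $\gamma_N\to\gamma$.

By Hurwitz's theorem, $B\subset\pi_N(B')$ for a fixed compact set $B'$ on which $\pi_N$ is injective. The claims about $P$ and $\rho$ follow. If $g\in Q$ and $gB$ meets $B$, then $g=\gamma_N$ for some $\gamma$ such that $\gamma B'$ meets $B'$. This bounds the overlap.

(2) The element $T_N$ is a rotation through $2\pi/N$ about $p$. Hence
$$\sinh d_N\,\sin(\pi/N)=\sinh\tfrac12d(i,T_Ni)\to\tfrac12,$$
and $e^{d_N}\sim N/\pi$. Any limit of $p$ is fixed by $T$, so $p\to\infty$, and $r-d_N$ tends to the Busemann function $-\log y$. Finally, $\nabla\xi$ is orthogonal to $\nabla r$ and has length $N/(2\pi\sinh r)\to y$.

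(3) The set $U_p(1)\cup\{p\}$ is a bounded open neighborhood of $p$. Its boundary lies in the $T_N$-orbit of $\pi_N([0,1]+i)$, on which $r-d_N\to0$. ∎

In particular, the distance between distinct points of $P$ tends to infinity.

### 2.2. Cutoffs

We fix three $Q$-equivariant objects.

* A smooth map $\Phi:\mathbb H\to\mathbb H$ which collapses each ball $B(q,2)$, $q\in P$, to its center, preserves $B(q,3)$, and is the identity elsewhere. Composition with $\Phi$ makes a function constant deep in the cusps.
* A smooth function $\chi$ which vanishes where $d(\cdot,P)\le1$ and equals $1$ where $d(\cdot,P)\ge2$.
* The function $W(w)=\int_{B(w,1/4)}W_0\,dA_0$, where
$$W_0=(\rho-1)\,1_{d(\cdot,P)\ge1}+1_{1\le d(\cdot,P)\le2}.$$

We take $\Phi$ and $\chi$ radial around each $q$, with profiles independent of $N$. The function $W$ is bounded and supported in $Y'$. Since the points of $P$ have stabilizers of order $N$, Lemma 2.1.1 gives
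$$\int_{Q\backslash\mathbb H}W\,dA\ll1/N.\tag{2.1}$$

We also extend the coordinate $x$ from the chosen cusp to all of $Y$. Define $\eta:Y\to\mathbb R/N\mathbb Z$ to be $x$ on $U_p(2)$, to be $\xi\circ\Phi$ outside $U_p(1)$, and to be $x+\vartheta(y)(\xi-x)$ in between. Then $\eta\circ T_N=\eta+1$, and $\eta\to x$ smoothly on compact sets. Moreover,
$$|\nabla\eta|+|\Delta_0\eta|\ll e^{-(r-d_N)}\,1_{d(\cdot,P)\ge2}\qquad\text{outside }U_p(2).\tag{2.2}$$

### 2.3. Functions on a cusp

For a function $u$ on a cusp, let $u^\flat$ be $u$ minus its constant term.

**2.3.1. Lemma.** *Let $b\in\{a-2,a-1\}$. Suppose that $u$ and $f=(\Delta-z)u$ are square integrable on the cusp $\{x\in\mathbb R/\ell\mathbb Z,\ y>b\ell\}$. Then*
$$\|(y/\ell)u^\flat\|_{y>(b+1)\ell}\ll\|u^\flat\|_{b\ell<y<(b+1)\ell}+\|f\|.$$

*Proof.* Let $\psi(y/\ell)$ be a cutoff that vanishes near $y=b\ell$ and equals $1$ for $y\ge(b+1)\ell$. The Dirichlet integral of $\psi u^\flat$ equals
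$$\lambda\|\psi u^\flat\|^2+\|u^\flat\,d\psi\|^2+\operatorname{Re}\langle\psi f,\psi u^\flat\rangle.$$
By Wirtinger's inequality it is at least $4\pi^2\|(y/\ell)\psi u^\flat\|^2$. Since $(y/\ell)^2\ge\lambda$, the claim follows. ∎

## 3. The model case: the hyperbolic plane

This section collects what we need about the limit $N\to\infty$. Here $(r,\theta)$ are polar coordinates at $i$. The resolvent kernel of $\Delta_0$ extends continuously to $\varepsilon=0$, and at large distances it has the form
$$G_0(w,w')=c(s)\,u^s\bigl(1+O(u^2)\bigr),\qquad u=\frac{yy'}{(x-x')^2+y^2+y'^2},\tag{3.1}$$
with $c(s)\ne0$. This expansion may be differentiated.

### 3.1. An estimate on shells

For $o\in\mathbb H$, put
$$\mathcal S_o(v)=\sup_{R\ge0}\int_{R\le d(o,\cdot)\le R+1}(|v|^2+|\nabla v|^2)\,dA_0.$$

**3.1.1. Lemma.** *If $v$ and $f=(\Delta_0-z)v$ lie in $L^2(\mathbb H)$, then*
$$\mathcal S_o(v)\ll J:=\int|f|\,(|v|+|\nabla v|)\,dA_0.$$

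*Proof.* We may assume $o=i$ and, by density, $v\in C_c^\infty$. The imaginary and real parts of $\langle f,v\rangle$ give
$$\varepsilon(\|v\|^2+\|\nabla v\|^2)\ll J.$$
Write $v=y^{1/2}V$, $f=y^{1/2}F$ and $\tau=-\log y$, and set
$$e(\tau)=\int\left(|V_\tau|^2+(\lambda-\tfrac14)|V|^2-e^{-2\tau}|V_x|^2\right)dx.$$
The equation gives
$$e'(\tau)=2\int e^{-2\tau}|V_x|^2dx-2\operatorname{Re}\int(F+i\varepsilon V)\overline{V_\tau}\,dx.$$
The last term has $L^1(d\tau)$-norm $\ll J$. Since $\int e'=0$, we get $\iint e^{-2\tau}|V_x|^2\ll J$, and then $|e|\ll J$.

Hence the integral of $|v|^2+|\nabla v|^2$ over any strip $\tau_0\le\tau\le\tau_0+1$ is $\ll J$. On the half plane $|w|\le1$ we have $\tau=r+O(1)$. The other half is treated by applying $w\mapsto-1/w$. ∎

### 3.2. Radiation fields, and a characterization of the resolvent

In this subsection $\varepsilon=0$. The following lemma is a form of the asymptotics of Strichartz [Sr].

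**3.2.1. Lemma.** *Suppose that $\mathcal S_i(u)<\infty$ and that $(\Delta_0-\lambda)u=0$ outside a compact set. Put $V=(\sinh r)^{1/2}u$. There are unique $\alpha,\beta\in L^2(S^1)$ such that the squared $L^2(S^1)$-norms of*
$$V-\alpha e^{itr}-\beta e^{-itr}$$
*and of its $r$-derivative tend to $0$ in Cesàro mean. For $\gamma\in\mathrm{PSL}_2(\mathbb R)$, the pair attached to $u\circ\gamma$ is*
$$\bigl(|\gamma'|^s\,\alpha\circ\gamma,\ |\gamma'|^{1-s}\,\beta\circ\gamma\bigr).$$

*Proof.* For $r\ge R_1$, the Fourier coefficients of $V$ satisfy
$$V_m''=(q_m-t^2)V_m,\qquad q_m=(m^2-\tfrac14)/\sinh^2r.$$
Hence $V_m=\alpha_me^{itr}+\beta_me^{-itr}+o(1)$, together with the first derivative. By Fatou's lemma, $\sum(|\alpha_m|^2+|\beta_m|^2)<\infty$.

For $m\ne0$, the function $|V_m'|^2+(t^2-q_m)|V_m|^2$ has derivative $-q_m'|V_m|^2\ge2q_m|V_m|^2$. Its limit is $2t^2(|\alpha_m|^2+|\beta_m|^2)$. Therefore
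$$|V_m'|^2+t^2|V_m|^2\le2t^2(|\alpha_m|^2+|\beta_m|^2)+q_m|V_m|^2,\qquad\sum_{m\ne0}\int_{R_1}^\infty q_m|V_m|^2dr<\infty.$$
So the modes with $|m|$ large contribute arbitrarily little to the Cesàro means. This proves the first claim.

The quantity $\limsup_R\frac1R\int_{B(i,R)}|\cdot|^2$ is invariant under isometries. Near the boundary, $r(\gamma w)=r(w)-\log|\gamma'(\theta)|+o(1)$. This gives the transformation rule for continuous $\alpha,\beta$, and the general case follows by approximation in $L^2$. ∎

**3.2.2. Proposition.** *Let $\mathcal R:C_c(\mathbb H)\to C^1(\mathbb H)$ be a linear map with $(\Delta_0-\lambda)\mathcal Rf=f$. Assume:*

1. *$\mathcal S_i(\mathcal Rf)<\infty$ for all $f$;*
2. *$\mathcal R$ commutes with $\Gamma$;*
3. *$\operatorname{Im}\int\mathcal Rf\cdot\bar f\,dA_0\ge0$ for all $f$;*
4. *$\int\mathcal Rf'\cdot[\Delta_0,\psi]\mathcal Rf\,dA_0=0$ whenever $\psi=(1-\vartheta(r/L))e^{ik\theta}$ and $f,f'$ are supported in $B(i,L)$.*

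*Then $\mathcal R=G_0$.*

*Proof.* Let $(\alpha_f,\beta_f)$ be the pair attached to $u=\mathcal Rf$, and put $u'=\mathcal Rf'$. By (4) and Green's formula, the integral of $e^{ik\theta}(u\partial_ru'-u'\partial_ru)$ over the circle of radius $R$ tends to $0$. Taking Cesàro means, for all $k$, gives
$$\alpha_f\beta_{f'}=\beta_f\alpha_{f'}\quad\text{almost everywhere.}$$
Let $f$ run through a countable $\Gamma$-invariant set. The vectors $(\alpha_f(\theta),\beta_f(\theta))$ then span a space $\mathcal L(\theta)\subset\mathbb C^2$ of dimension at most one. By (2),
$$\mathcal L(\theta)=\operatorname{diag}\bigl(|\gamma'(\theta)|^s,|\gamma'(\theta)|^{1-s}\bigr)\,\mathcal L(\gamma\theta)\qquad(\gamma\in\Gamma).$$

If $\mathcal L(\theta)$ is spanned by $(\alpha,\beta)$ with $\alpha\beta\ne0$, let $\varrho(\theta)$ be the phase $(\beta/\alpha)/|\beta/\alpha|$. Otherwise put $\varrho(\theta)=0$. Fix $\theta_0\in S^1$ and consider the bounded function
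$$g\mapsto|g'(\theta_0)|^{2it}\varrho(g\theta_0)$$
on $\mathrm{PSL}_2(\mathbb R)$. It is left invariant under $\Gamma$, and right invariant under the unipotent subgroup fixing $\theta_0$. The horocycle flow on $\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$ is ergodic [Mo], so this function is constant. It also transforms by a non-trivial character under the geodesic flow, because $t\ne0$. Hence it vanishes.

Thus $\mathcal L(\theta)$ is $0$, $\mathbb C(1,0)$ or $\mathbb C(0,1)$. Since $\Gamma$ is ergodic on $S^1$, one of these cases holds almost everywhere. Green's formula and (3) give $\|\alpha_f\|\ge\|\beta_f\|$. So $\beta_f=0$ in every case.

By (3.1), $G_0f$ also has $\beta=0$. The difference $\mathcal Rf-G_0f$ is an eigenfunction on all of $\mathbb H$. Each of its Fourier coefficients is a multiple of a real function, so $|\alpha_m|=|\beta_m|=0$, and the difference vanishes. ∎

### 3.3. Boundary values

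We again allow $\varepsilon\ge0$. Let $v$ be a solution of $(\Delta_0-z)v=0$ on $\mathbb H$ which is bounded for $y\le1$. Define a distribution on $\mathbb R$ by
$$\operatorname{bv}(v)(\phi)=\frac1{2s-1}\lim_{y\to0}\int(v\,\partial_yu-u\,\partial_yv)\,dx,\qquad u=\phi(x)y^s.\tag{3.2}$$
The limit exists, because the $y$-derivative of the integral is $y^s\int\phi''v\,dx$. Since $y\partial_yv$ is bounded, the limit is unchanged if $u$ and $y\partial_yu$ are altered by $O(y^2)$ on a bounded range of $x$.

For $\nu\ne0$, let $k_\nu(y)$ be the multiple of $y^{1/2}K_{s-1/2}(2\pi|\nu|y)$ in whose expansion at $0$ the coefficient of $y^{1-s}$ is $1$. Put $k_0(y)=y^{1-s}$.

**3.3.1. Lemma.** *Suppose that $\operatorname{bv}(v)=0$.*

1. *If $v$ is bounded on $\mathbb H$, then $v=0$.*
2. *If $v=cy^s+\sum_{m\in\mathbb Z}c_mk_{m/\ell}(y)e^{2\pi imx/\ell}$, then all $c_m$ vanish.*

*Proof.* (1) Fix $w$, and let $\psi=\vartheta(|x|/L)\vartheta(y/L)$. Apply Green's formula to $v$ and $\psi G_0(w,\cdot)$. By (3.1) and (3.2) the boundary term vanishes, so
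$$|v(w)|\ll\int\bigl|[\Delta_0,\psi]G_0(w,\cdot)\bigr|\,dA_0\ll L\int_0^{2L}\frac yL\cdot\frac{y^{1/2}}L\,\frac{dy}{y^2}\ll L^{-1/2}.$$
Now let $L\to\infty$.

(2) Take $\phi=\phi_0e^{-2\pi imx/\ell}$ with $\sum_k\phi_0(x+k\ell)=1$. Then $\operatorname{bv}(v)(\phi)=\ell c_m$. ∎

## 4. The resolvent of the infinite cover

From now on $\varepsilon>0$, and $G(w,w')$ is the kernel of $(\Delta-z)^{-1}$ on $L^2(Y)$. It is symmetric and $Q$-invariant. We put $Gf=\int G(\cdot,w')f(w')\,dA_0(w')$, so that $(\Delta_0-z\rho)Gf=f$.

### 4.1. The main estimate, and two inequalities

**4.1.1. Theorem.** *There are $N_0$ and $c>0$ such that, for $N\ge N_0$, $\lambda\in I$, $0<\varepsilon\le\varepsilon_1$ and $w\in Y'$,*
$$\int_{Y'}e^{2c\,d(w,\cdot)/N}\,|G(w,\cdot)|^2\,dA\ll N.$$

For parameters $K\ge1$ and $D>0$, put
$$\kappa=\frac1{K^2N},\qquad\mu_o=\exp\bigl(2\kappa\min(D,d(o,\cdot))\bigr),\qquad\omega=\varepsilon+N^{-1}1_{Y'}.$$
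Define
$$M^2=\sup_{w\in Y'}\int_Y\mu_w|G(w,\cdot)|^2\,\omega\,dA,\qquad j(w)=\varepsilon\int_Y\mu_w|G(w,\cdot)|^2\,dA.$$
Since $Q\backslash Y'$ is compact, the supremum is attained, and $M$ is continuous in $z$. It suffices to find $K$ such that $M\le K$ for all large $N$, all $z$ and all $D$.

**4.1.2. Lemma.** *Let $1\le R_0\le N$, and let $\Omega\subset Y$ contain $Y\smallsetminus B(o,R_0)$. If $u\in L^2(\Omega)$ solves $(\Delta-z)u=0$ outside $B(o,R_0)$, then*
$$\varepsilon\int_\Omega\mu_o|u|^2dA\ll\varepsilon\int_\Omega|u|^2dA+\kappa\int_{\Omega\cap Y'}\mu_o|u|^2dA.$$

*Proof.* Put $\mu=\exp\bigl(2\kappa\min(D,(d(o,\Phi(\cdot))-R_0-5)_+)\bigr)$. This function is comparable to $\mu_o$ and equals $1$ on $B(o,R_0+2)$. Its gradient is $\ll\kappa\mu_o$ and is supported where $d(\cdot,P)\ge2$. Multiplying the equation by $(\mu-1)\bar u$ and taking imaginary parts gives
$$\varepsilon\int(\mu-1)|u|^2dA=\operatorname{Im}\int\bar u\,\nabla\mu\cdot\nabla u\,dA_0.$$
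Now apply the interior estimate. ∎

For $w\in Y'$, the lemma gives
$$j(w)\ll\varepsilon\|G(w,\cdot)\|^2+M^2/K^2.\tag{4.1}$$
By Lemma 2.1.1(3) and the local Sobolev inequality, $\|G(w,\cdot)\|\ll1/\varepsilon$. If $\varepsilon N$ exceeds a suitable constant $C_1$, the last term in the lemma is absorbed by the left side. Hence
$$M^2\ll1/\varepsilon\qquad\text{if }\varepsilon N\ge C_1.\tag{4.2}$$

**4.1.3. Lemma.** *Let $u\in L^2(Y)$ solve $(\Delta_0-z\rho)u=f$. Suppose that $|f|\le1$ and that $f$ is supported in an annulus $R_0\le d(o,\cdot)\le R_0+L$, with $R_0\ge0$. Then*
$$\mathcal S_o(\chi u)\ll_Le^{R_0}+\int W|u|^2dA.$$

*Proof.* We have
$$(\Delta_0-z)(\chi u)=\chi f+z(\rho-1)\chi u+[\Delta_0,\chi]u.$$
The last two terms are $\ll W_0(|u|+|\nabla u|)$. By Lemma 3.1.1 and the interior estimate,
$$\mathcal S_o(\chi u)\ll_Le^{R_0/2}\mathcal S_o(\chi u)^{1/2}+e^{R_0}+\int W|u|^2dA.$$
The left side is finite, so the claim follows. ∎

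### 4.2. Eisenstein series

For $q\in P$, let $E_q$ be the unique solution of $(\Delta-z)E_q=0$ on $Y$ with $E_q-1_{U_q(1)}y^s\in L^2(Y)$. Explicitly,
$$E_q=e_q-(\Delta-z)^{-1}(\Delta-z)e_q,\tag{4.3}$$
where $e_q=(1-\vartheta(y/a))y^s$ on $U_q(1)$ and $e_q=0$ elsewhere. The family $(E_q)$ is $Q$-equivariant. In particular $E_q$ has period $1$ in $x$, and on $U_q(1)$,
$$E_q=y^s+\sum_{m\in\mathbb Z}c_mk_m(y)e^{2\pi imx}.$$

**4.2.1. Lemma.**

1. *We have $c_0\ll1$ and $\varepsilon\|E_q\|^2_{Y\smallsetminus U_q(2)}\ll N$.*
2. *For $w\in Y$, we have $\sum_{q:\,w\notin U_q(a)}\mu_q(w)|E_q(w)|^2\ll Nj(w)$.*
3. *For a $Q$-invariant function $V\ge0$,*
$$\int_{Y\smallsetminus U_q(a)}V\mu_q|E_q|^2dA\ll N^2\int_{Q\backslash Y}Vj\,dA.$$

*Proof.* (1) We use Harish-Chandra's positivity argument for the Maass–Selberg relation [HC, IV §8]; see also [Sa, §3.5]. Let $e=y^s+c_0y^{1-s}$. Green's formula gives
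$$\varepsilon\left(\|E_q\|^2_{Y\smallsetminus U_q(2)}+\|E_q^\flat\|^2_{U_q(2)}\right)=-N\operatorname{Im}(\bar ee')(2)=N\left(-2^{1-2\sigma}t|c_0|^2+O(1+|c_0|)\right).$$
The left side is non-negative, and both claims follow.

(2) If $w\notin U_q(a)$, the constant term of $G(w,\cdot)$ on $U_q(a)$ is a square integrable solution. It therefore equals $Cy^{1-s}$ for some $C$. Integrating by parts in (4.3) gives $E_q(w)=N(2s-1)C$. Hence
$$\varepsilon\|G(w,\cdot)\|^2_{U_q(a)}\ge\frac{\varepsilon N|C|^2a^{1-2\sigma}}{2\sigma-1}\gg\frac{|E_q(w)|^2}N.$$
By Lemma 2.1.2(3), $\mu_w\asymp\mu_q(w)$ on $U_q(a)$. Now sum over $q$.

(3) Unfold the integral, using that the stabilizer of $q$ has order $N$, and apply (2). ∎

### 4.3. Convergence to the model

In this subsection $K$ is fixed. We consider a sequence $N\to\infty$, with $z$ and $D$ depending on $N$, along which $M\le K$. We choose a cusp and normalize as in §2.1, and $r=d(p,\cdot)$ again. In the proofs we pass to subsequences freely, and we assume that $z$ converges.

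**4.3.1. Proposition.** *If $f_N\to f$ uniformly, with supports in a fixed compact set and all functions continuous, then $Gf_N-G_0f\to0$ in $C^1_{\mathrm{loc}}(\mathbb H)$. Moreover,*
$$\limsup_N\int_{Q\backslash Y'}j\,dA\ll1,\tag{4.4}$$
*with a constant independent of $K$.*

*Proof.* Let $f$ be supported in $B(i,L)$, with $|f|\le1$. The translates of its support lie in $Y'$ and have bounded overlap. So, for $w\in Y'$,
$$\sum_{g\in Q}|Gf(gw)|^2\ll_L\|G(w,\cdot)\|^2_{Y'}\le NK^2.$$
By (2.1), $\int W|Gf|^2dA\ll_LK^2$. Lemma 4.1.3 now gives
$$\mathcal S_i(\chi Gf)\ll_LK^2.\tag{4.5}$$
By elliptic regularity and a diagonal argument, we may assume that $Gf_N\to\mathcal Rf$ in $C^1_{\mathrm{loc}}$ whenever $f_N\to f$ as in the statement.

If $\varepsilon$ has a positive limit, then $\mathcal Rf\in L^2(\mathbb H)$, so $\mathcal R=G_0$. Otherwise we check the hypotheses of Proposition 3.2.2. The first follows from (4.5). The second follows from $\gamma_N\to\gamma$. The third follows from
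$$\operatorname{Im}\int Gf\cdot\bar f\,dA_0=\varepsilon\|Gf\|^2.\tag{4.6}$$
For the fourth, $(\psi\circ\Phi)Gf$ lies in the domain of $\Delta$, so symmetry of $\Delta$ gives
$$\int Gf'\cdot[\Delta_0,\psi\circ\Phi]Gf\,dA_0=0.$$
The commutator has coefficients $O(e^{-d(i,\cdot)})$, supported where $\chi=1$. By (4.5) we may pass to the limit. Thus $\mathcal R=G_0$.

To prove (4.4), fix $\tilde w\in\mathbb H$ and let $w=\pi_N(\tilde w)$. Cut off $G_0(\tilde w,\cdot)$ at distance $1$ from $\tilde w$, and transport it to $Y$ by $\pi_N$. This writes $G(w,\cdot)=u+Gf_N$ with $\|u\|\ll1$ and $f_N\to f$. By (4.6) and the first part,
$$\limsup_N\varepsilon\|G(w,\cdot)\|^2\ll1+\Bigl|\int G_0f\cdot\bar f\,dA_0\Bigr|\ll1,$$
uniformly in $\tilde w$. Hence $\limsup j(w)\ll1$ by (4.1). Since $j\le K^2$ on $Y'$ and $X$ has finite area, Fatou's lemma gives (4.4). ∎

**4.3.2. Proposition.** *Let $E=E_p$.*

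1. *We have $E\circ\pi_N-y^s\to0$ locally uniformly on $\mathbb H$. On $U_p(2)$, the function $E-y^s$ and its derivatives under $y\partial_x$ and $y\partial_y$ are $o(y^\sigma)$, uniformly.*
2. *We have $\limsup N^{-1}\int_{Y\smallsetminus U_p(2)}\mu_p|E|^2\omega\,dA\ll1$.*
3. *We have $\limsup N^{-1}\int e^{-(r-d_N)/2}(|E|^2+|\nabla E|^2)\,dA_0\ll1$, where the integral is over $\{d(\cdot,P)\ge2\}\smallsetminus U_p(2)$.*

*The constants in (2) and (3) are independent of $K$.*

*Proof.* We first bound $E$ on shells. Let $u$ be obtained from $E$ by subtracting $(1-\vartheta(y))(y^s+c_0y^{1-s})$ on $U_p(1)$. Then $u\in L^2(Y)$. The function $(\Delta_0-z\rho)u$ is bounded, and is supported where $r=d_N+O(1)$.

By Lemma 4.2.1(3) and (2.1),
$$\int_{Y\smallsetminus U_p(a)}W|E|^2dA\ll NK^2.$$
By Lemma 4.2.1(2), $|E|^2\ll NK^2$ on $U_p(1)\smallsetminus U_p(a)$. Lemma 2.3.1 with $\ell=1$, and elliptic regularity, extend this bound to $E^\flat$ on $U_p(a)$. Since $\int_{U_p(1)}W\,dA\ll1$, we get $\int W|u|^2dA\ll NK^2$. Lemma 4.1.3 gives $\mathcal S_p(\chi u)\ll NK^2$. By invariance under $T_N$,
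$$\sup_{R\ge-L}\int_{\substack{R\le r-d_N\le R+1\\|\xi|\le L}}\bigl(|\chi E|^2+|\nabla(\chi E)|^2\bigr)\,dA_0\ll_LK^2.\tag{4.7}$$

We may therefore assume that $E\circ\pi_N$ converges to a solution $E_\infty$ on $\mathbb H$. It is bounded for $y\le1$ by (4.7), and it has the form in Lemma 3.3.1(2), with $c=\ell=1$.

For $\phi\in C_c^\infty(\mathbb R)$, put $v=\phi(\eta)\vartheta(y/2)E$, where the factor $\vartheta$ is $1$ outside $U_p(2)$. For $f\in C_c(\mathbb H)$, symmetry of $\Delta$ gives
$$\int fv\,dA_0=\int Gf\cdot(\Delta_0-z\rho)v\,dA_0.$$
On the support of $v$ we have $d(i,\cdot)=r-d_N+O(1)$. By (2.2), (4.5) and (4.7), the $R$-th shell contributes $O_K(e^{-R})$. So the identity passes to the limit.

By (3.1), $G_0f=\alpha(x)y^s+O(y^2)$ for a smooth function $\alpha$. Green's formula turns the limiting identity into $\operatorname{bv}(E_\infty)(\phi\alpha)=0$. If $f$ is close to a point mass, then $\alpha$ has no zero on a given bounded interval. Hence $\operatorname{bv}(E_\infty)=0$, and $E_\infty=y^s$. In particular $c_0\to0$, and Lemma 2.3.1 gives the rest of (1).

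Claim (3) follows from (1), (4.7) and dominated convergence on a fundamental sector for $T_N$.

Finally, Lemma 4.2.1(3) and (4.4) give
$$\int_{Y'\smallsetminus U_p(2)}\mu_p|E|^2dA\ll N^2$$
for large $N$. Lemmas 4.1.2 and 4.2.1(1) then give $\varepsilon\int_{Y\smallsetminus U_p(2)}\mu_p|E|^2dA\ll N$. This proves (2). ∎

### 4.4. Proof of Theorem 4.1.1

Suppose that, for every $K$, there are arbitrarily large $N$, and some $z$ and $D$, with $M>K$. By (4.2), $M\ll1$ at $\varepsilon=\varepsilon_1$. So for large $K$ we can arrange $M=K$, by continuity in $\varepsilon$.

Now let $K\to\infty$. For each $K$ take $N$ so large that the conclusions of Proposition 4.3.2 hold along the resulting sequence, for every cusp. This is possible because their constants do not depend on $K$. By (4.2), $\varepsilon\to0$. We may assume that $\lambda$ converges.

*An extremal solution.* Let the supremum defining $M$ be attained at $w_N$. Put
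$$f_N=K^{-2}\,\overline{G(w_N,\cdot)}\,\mu_{w_N}\omega,\qquad v_N=(\Delta-z)^{-1}f_N.$$
By Cauchy–Schwarz, for every function $u$,
$$\Bigl|\int f_Nu\,dA\Bigr|\le K^{-1}\Bigl(\int\mu_{w_N}|u|^2\omega\,dA\Bigr)^{1/2}.\tag{4.8}$$
In particular,
$$v_N(w_N)=1,\qquad|v_N|\le e^{\kappa d(\cdot,w_N)}\quad\text{on }Y'.\tag{4.9}$$

*Rescaling.* Translate by $Q$ and pass to a subsequence. Then, for a fixed cusp, $w_N=\pi_N(x_N+iy_N)$ with $0\le x_N\le1$ and $1\ll y_N\le aN$. Thus $d(p,w_N)\ll\log N$, and $\mu_{w_N}\asymp\mu_p$. Put $h=\max(2,y_N)$. We may assume that $h$ converges in $[2,\infty]$ and that $N/h\to\ell\in[1/a,\infty]$.

Consider the functions $w\mapsto v_N(\pi_N(hw))$ on $\mathbb H$. By (4.8), their images under $\Delta_0-z$ tend to $0$ in $L^2_{\mathrm{loc}}$, and also $\|f_N\|_{U_p(1)}\to0$. By (4.9) they are at most $1+o(1)$ on compact subsets of $\{y<a\ell\}$. If $\ell<\infty$, they are locally bounded above this height too, by Lemma 2.3.1 and the differential equation for the constant term.

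A subsequence therefore converges locally uniformly to a solution $v$ of $(\Delta_0-\lambda)v=0$, with $|v|\le1$ for $y<a\ell$. The points $(x_N+iy_N)/h$ stay in a compact set, so $v\ne0$.

If $\ell<\infty$, then $v$ has period $\ell$. Apply Green's formula on $U_p(h)$ to $v_N$ and
$$u=k_{mh/N}(y/h)\,e^{-2\pi imx/N}.$$
We have $\int_{U_p(h)}|u|^2\omega\,dA\ll_{m,\ell}1$; for $m=0$ this uses $\varepsilon\asymp2\sigma-1$. By (4.8), the $m$-th Fourier coefficient of $v$ has zero Wronskian with $k_{m/\ell}$. So $v$ has the form in Lemma 3.3.1(2), with $c=0$.

In both cases, Lemma 3.3.1 gives a contradiction once we show that $\operatorname{bv}(v)=0$.

*The boundary value vanishes.* Let $\phi$ be smooth and supported in an interval of length less than $1/a$. We regard it as a function on $\mathbb R/(N/h)\mathbb Z$, and put
$$u_N=h^{-s}\,\phi(\eta/h)\,\vartheta(y/h)\,E,$$
where the factor $\vartheta$ is $1$ outside $U_p(2)$. This function lies in the domain of $\Delta$, so
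$$\int v_N\,(\Delta-z)u_N\,dA=\int f_Nu_N\,dA.\tag{4.10}$$
Each $T_N$-orbit has $O(h)$ of its $N$ points in the support of $\phi(\eta/h)$. By Proposition 4.3.2(1) and (2),
$$\int\mu_p|u_N|^2\omega\,dA\ll h^{1-2\sigma}+(\varepsilon+N^{-1})\int_2^{2h}(y/h)^{2\sigma-1}\frac{dy}y\ll1.$$
By (4.8), the right side of (4.10) tends to $0$.

On compact sets in the rescaled coordinates, the integrand on the left converges to $v\cdot(\Delta_0-\lambda)(\phi(x)\vartheta(y)y^s)$. It remains to bound the tails.

On $U_p(2)$, below height $h$, we have $|(\Delta-z)u_N|\ll(y/h)^{3/2}$. So the part of $U_p(2)$ with $y<\delta h$ contributes $O(\delta^{1/2})$.

Outside $U_p(2)$, write $r'=r-d_N$. By (4.9), $|v_N|\ll e^{r'/8}$ on $Y'$. By (2.2), Cauchy–Schwarz and Proposition 4.3.2(3), the part with $r'>R$ contributes
$$\ll\frac{h^{-1/2}}N\int_{r'>R,\ d(\cdot,P)\ge2}e^{-7r'/8}(|E|+|\nabla E|)\,dA_0\ll h^{-1/2}e^{-R/8}.$$
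If $h\to\infty$, this disposes of the whole complement of $U_p(2)$. If $h$ is bounded, the part of the support with $r'\le R$ lies in a fixed compact set. In either case we conclude that
$$\int v\cdot(\Delta_0-\lambda)\bigl(\phi(x)\vartheta(y)y^s\bigr)\,dA_0=0.$$
By Green's formula, $\operatorname{bv}(v)(\phi)=0$. A partition of unity gives $\operatorname{bv}(v)=0$, which is the required contradiction.

Hence $M\le K$ for some fixed $K$ and all large $N$. Letting $D\to\infty$ proves the theorem, with $c=K^{-2}$. ∎

## 5. Finite covers

We now fix $N\ge N_0$ and put $\kappa=c/N$, as in Theorem 4.1.1.

### 5.1. A reproducing formula for cusp forms

Let $H\subset Q$ be torsion-free of finite index, so that $\Gamma_H\backslash\mathbb H=H\backslash Y$. Put
$$Y''=Y\smallsetminus\bigcup_qU_q((a-1)N).$$
By Lemma 2.3.1, a cusp form $\varphi$ on $H\backslash Y$ with eigenvalue $\nu\in I$ satisfies
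$$\|\varphi\|_{H\backslash Y}\ll\|\varphi\|_{H\backslash Y''}.\tag{5.1}$$

Let $R\ge10$ and $\varepsilon=\varepsilon_1e^{-\kappa R}$. For $w\in Y''$, put $\psi_w=\vartheta(d(w,\Phi(\cdot))-R+6)$. This function equals $1$ on $B(w,R-8)$, is supported in $B(w,R)$, and is constant on every $U_q(aN)$.

Let $\mathcal A(w,\cdot)$ be $\psi_wG(w,\cdot)$ with its constant terms on all $U_q(aN)$ removed. Let $\mathcal B(w,\cdot)=[\Delta,\psi_w]G(w,\cdot)$. Both kernels are $Q$-invariant. Theorem 4.1.1, Lemma 2.3.1 and the interior estimate give
$$\varepsilon^2\|\mathcal A(w,\cdot)\|^2+\|\mathcal B(w,\cdot)\|^2\ll Ne^{-2\kappa R}.\tag{5.2}$$
We have $(\Delta-z)(\psi_wG(w,\cdot))=\delta_w+\mathcal B(w,\cdot)$. Since $\varphi$ has no constant terms, it follows that
$$\varphi(w)=(\nu-z)\int_Y\mathcal A(w,\cdot)\,\varphi\,dA-\int_Y\mathcal B(w,\cdot)\,\varphi\,dA.\tag{5.3}$$

### 5.2. Counting cusp forms

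*Proof of Theorem 1.1.3.* Let $(\varphi_k)$ be orthonormal cusp forms with eigenvalues in $I\cap[\lambda-\varepsilon,\lambda+\varepsilon]$. The ball $B(w,R)$ injects into $H\backslash\mathbb H$. So (5.2), (5.3) and Bessel's inequality give
$$\sum_k|\varphi_k(w)|^2\ll Ne^{-2\kappa R}\qquad(w\in Y'').$$
Integrate over $H\backslash Y''$ and use (5.1). The number of these forms is $\ll Ne^{-2\kappa R}[\Gamma:\Gamma_H]$. Finally, $I$ is covered by $O(e^{\kappa R})$ such intervals. ∎

*Proof of Theorem 1.1.2.* Scale the two matrices in (1.1) to have determinant $1$. Up to signs, which can be adjusted, their traces and the trace of their product are $2\cos(\pi/N)$, $0$ and $1$. The standard generators of the triangle group $Q_N$ have the same traces, and an irreducible pair in $\mathrm{SL}_2(\mathbb C)$ is determined up to conjugacy by these three numbers. So (1.1) induces a faithful representation of $Q_N$. Thus $\Gamma(N;\mathfrak m)=\Gamma_H$ for a normal subgroup $H\subset Q_N$, of index at most $\operatorname{Nm}(\mathfrak m)^4$.

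An element of word length $L$ is represented by a matrix over $\mathbb Z[\zeta]$ whose entries have absolute value at most $2^L$ in every complex embedding. If it is a non-trivial element of $H$, this matrix is scalar modulo $\mathfrak m$ but is not scalar. Hence
$$\operatorname{Nm}(\mathfrak m)\le2^{(L+1)N}.$$
Since $H$ is normal and $Q_N$ is cocompact, every non-trivial element of $H$ moves every point by $\gg_N\log\operatorname{Nm}(\mathfrak m)$, for all but finitely many $\mathfrak m$. Now apply Theorem 1.1.3. ∎

### 5.3. Random covers

Let $H_0$ be the fundamental group of a closed orientable surface of genus at least $2$. For $x\in\mathbb C[H_0]$, let $\|x\|_{\mathrm{reg}}$ be its operator norm on $\ell^2(H_0)$. We use two known results.

* *Rapid decay* [Jo]. There is $C$ such that $\|x\|_{\mathrm{reg}}\le C(1+L)^C\|x\|_{\ell^2}$ whenever $x$ is supported on words of length at most $L$.
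* *Strong convergence* [MPH]. Let $\tau_n$ be the composition of a uniformly random homomorphism $H_0\to S_n$ with the standard $(n-1)$-dimensional representation of $S_n$. For every $x\in\mathbb C[H_0]$, we have $\|\tau_n(x)\|\to\|x\|_{\mathrm{reg}}$ in probability.

Fix $L$. The elements supported on words of length at most $L$ form a finite-dimensional space. Using a finite net in its unit sphere, we see that with probability tending to $1$,
$$\|\tau_n(x)\|\le2C(1+L)^C\|x\|_{\ell^2}\quad\text{for all such }x.\tag{5.4}$$

*Proof of Theorem 1.1.1.* Let $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ and $N\ge7$. The image $H_0$ of $\Gamma(N)$ in $Q_N$ is the fundamental group of the compact modular curve $X(N)$. The subgroups of $\Gamma(N)$ of level $N$ are the groups $\Gamma_H$ with $H\subset H_0$.

Each subgroup of index $n$ is the stabilizer of $1$ for exactly $(n-1)!$ transitive homomorphisms $H_0\to S_n$. A random homomorphism is transitive with probability tending to $1$, by strong convergence and the non-amenability of $H_0$. So we may work with random homomorphisms.

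Let $\mathcal F\subset Y$ be a fundamental domain for $H_0$ which is bounded in $\mathbb H$. The orthogonal complement of $L^2(H_0\backslash Y)$ in $L^2(H\backslash Y)$ is $L^2(\mathcal F)\otimes\mathbb C^{n-1}$. Extend $\mathcal A$ and $\mathcal B$ by zero for $w\notin Y''$. On this complement, $\mathcal B$ acts as
$$\sum_{g\in H_0}\mathcal B_g\otimes\tau_n(g),\qquad\mathcal B_g(w,w')=\mathcal B(w,gw').$$
Only elements of word length $O_N(R)$ occur, and (5.2) gives $\sum_g\|\mathcal B_g\|^2_{\mathrm{HS}}\ll_Ne^{-2\kappa R}$.

In an orthonormal basis of $L^2(\mathcal F)$, this operator is a matrix with entries $\tau_n(x_{kl})$, where $\sum\|x_{kl}\|^2_{\ell^2}=\sum\|\mathcal B_g\|^2_{\mathrm{HS}}$. Its norm is at most $(\sum\|\tau_n(x_{kl})\|^2)^{1/2}$. The same applies to $\varepsilon\mathcal A$. Thus (5.4) implies
$$\varepsilon\|\mathcal A\|+\|\mathcal B\|\ll_NR^Ce^{-\kappa R},$$
simultaneously for all $\lambda\in I$.

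Let $\varphi$ be a cusp form in the complement, with eigenvalue $\nu\in I$, and take $\lambda=\nu$. By (5.1) and (5.3),
$$\|\varphi\|\ll_NR^Ce^{-\kappa R}\|\varphi\|.$$
Fix $R$ so large that this forces $\varphi=0$. Then, whenever (5.4) holds for the corresponding $L$, every cusp form with eigenvalue in $I$ is invariant under $\Gamma(N)$. ∎
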